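\documentclass[12pt]{amsart}
\usepackage[OT2,T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Qpb}{\overline{\mathbb{Q}}_p}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\gq}{\mathfrak{q}}
\newcommand{\gP}{\mathfrak{P}}
\newcommand{\HH}{\mathrm{H}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\loc}{loc}
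\DeclareMathOperator{\trdeg}{trdeg}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\theoremstyle{plain}
\newtheorem{THM}[subsection]{Theorem}
\newtheorem{CONJ}[subsection]{Conjecture}
\newtheorem{CORO}[subsection]{Corollary}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}

\title{On the rigidity of Galois groups with restricted ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{11R32 (primary), 11J85, 11R23, 11R34 (secondary)}
\keywords{Neukirch--Uchida theorem, restricted ramification, anabelian geometry, $p$-adic logarithms, pro-$p$ groups}

\begin{document}

\begin{abstract}
We show that every isomorphism between the \'etale fundamental groups of two rings of $S$-integers comes from an isomorphism of rings, as soon as a single prime number is invertible in each of them. The set $S$ may be finite. For totally imaginary fields containing the $p$-th roots of unity, the maximal pro-$p$ quotient already has this property whenever it is of global type. The proofs rest on the algebraic independence of $p$-adic logarithms of algebraic numbers, recently announced by OpenAI.
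\end{abstract}
\maketitle

\section{Introduction}

To a number field $K$ and a set $S$ of finite primes of $K$ one attaches the ring $\cO_{K,S}$ of $S$-integers and the maximal extension $K_S$ of $K$ which is unramified at all finite primes outside $S$. The group $G_{K,S}=\Gal(K_S/K)$ is the \'etale fundamental group of $\Spec\cO_{K,S}$. A prime number $p$ is invertible in $\cO_{K,S}$ exactly when $S$ contains the set $S_p(K)$ of primes above $p$.

Consider two such pairs $(K_1,S_1)$ and $(K_2,S_2)$. A field isomorphism $\tau\colon K_{1,S_1}\to K_{2,S_2}$ which carries $K_1$ to $K_2$ and $S_1$ to $S_2$ gives rise to the isomorphism of profinite groups
\begin{equation}\label{eq:induced}
G_{K_1,S_1}\longrightarrow G_{K_2,S_2},\qquad g\longmapsto \tau g\tau^{-1}.
\end{equation}
We call an isomorphism \emph{geometric} if it has the form \eqref{eq:induced} for a unique such $\tau$. The same word will be used for quotients of these groups, $\tau$ being then an isomorphism between the corresponding subfields.

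\begin{CONJ}[Anabelian conjecture for arithmetic curves, cf. \cite{Iv14,Sh22}]\label{CONJ}
Assume that, for $i=1,2$, some prime number $p_i$ is invertible in $\cO_{K_i,S_i}$. Then every isomorphism of profinite groups $G_{K_1,S_1}\to G_{K_2,S_2}$ is geometric.
\end{CONJ}

This is the counterpart for number fields of Tamagawa's theorem on affine curves over finite fields \cite{Tam}. Some assumption on the $S_i$ is needed, since $G_{K,\emptyset}$ is trivial for both $K=\Q$ and $K=\Q(i)$. The case of absolute Galois groups is classical.

\begin{THM}[Neukirch, Uchida, \cite{Neu,Uch}]\label{THM:NU}
Conjecture \ref{CONJ} holds when $S_1$ and $S_2$ consist of all finite primes.
\end{THM}

Under additional hypotheses, Theorem \ref{THM:NU} was extended to stable sets of primes by Ivanov \cite{Iv17}, and to sets of non-zero Dirichlet density by Shimizu \cite{Sh22,Sh23}. Other recent variants deal with tame and pro-$\ell$-by-cyclotomic quotients of the absolute Galois group \cite{KS}, and with open homomorphisms \cite{OAIb}. Much less is known when $S$ is finite. If two prime numbers are invertible, Ivanov \cite{Iv14} showed that the decomposition groups at $S$ can be recovered from $G_{K,S}$ together with the cyclotomic character. To our knowledge, the literature contains no case of Conjecture \ref{CONJ} with finite sets $S_i$. Both halves of the classical proof break down there. Class groups obstruct Neukirch's characterization of decomposition groups, and a correspondence between finitely many primes gives no access to Chebotarev's theorem.

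The purpose of this article is to overcome both difficulties by means of $p$-adic transcendence theory. We use the algebraic independence of $p$-adic logarithms of algebraic numbers, known until now as the weak $p$-adic Schanuel conjecture and stated below as Theorem \ref{thm:logs}. Its proof was recently announced by OpenAI \cite{OAIa}. As far as we know that work has not yet been refereed, and we use it as a black box. \emph{All our theorems depend on it.} A reader who prefers not to rely on \cite{OAIa} should read them as consequences of the weak $p$-adic Schanuel conjecture. Everything else that we use is classical.

\begin{THM}\label{THM:profinite}
Conjecture \ref{CONJ} is true. It remains true when the groups $G_{K_i,S_i}$ are replaced by their maximal prosolvable quotients.
\end{THM}

We deduce Theorem \ref{THM:profinite} from a statement about a much smaller group, namely the maximal pro-$p$ quotient $G_{K,S}(p)=\Gal(K_S(p)/K)$, which is finitely presented when $S$ is finite. Suppose that $K$ is totally imaginary and contains the group $\mu_p$ of $p$-th roots of unity, and that $S\supseteq S_p(K)$. Following Wingberg \cite{Win}, we say that $G_{K,S}(p)$ is \emph{of global type} if no $p$-adic prime of $K_S(p)$ has an open decomposition group. This holds for instance if $|S|>\frac12[K:\Q]+2$, or if all local degrees of $K$ at $p$ are smaller than $\frac12[K:\Q]$ (Lemma \ref{lem:criterion}).

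\begin{THM}\label{THM:pro-p}
For $i=1,2$, let $K_i$ be a totally imaginary number field containing $\mu_p$ and let $S_i\supseteq S_p(K_i)$. If $G_{K_1,S_1}(p)$ is of global type, then every isomorphism $G_{K_1,S_1}(p)\to G_{K_2,S_2}(p)$ is geometric.
\end{THM}

The hypothesis of global type cannot be removed. When it fails and $p$ is odd, $G_{K,S}(p)$ is a free product of local Galois groups and of a free pro-$p$ group (see Lemma \ref{lem:criterion} and \cite[\S 10.9]{NSW}). We single out two applications to outer automorphism groups.

\begin{CORO}\label{CORO:out}
If some prime number is invertible in $\cO_{K,S}$, then $\Out(G_{K,S})\simeq\Aut(\cO_{K,S})$. In particular, for every prime number $p$, all automorphisms of the fundamental group of $\Spec\Z[1/p]$ are inner.
\end{CORO}

\begin{CORO}\label{CORO:irregular}
Let $p$ be odd and let $G$ be the Galois group of the maximal pro-$p$ extension of $\Q(\mu_p)$ unramified outside $p$. Then $\Out(G)$ is finite if and only if $p$ is irregular, in which case $\Out(G)\simeq(\Z/p\Z)^\times$.
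\end{CORO}

Let us explain the method. If $L$ is totally imaginary of degree $2r$, then most finite-order characters $\chi$ of its maximal multiple $\Z_p$-extension induce irreducible representations of $\Gal(\Qb/\Q)$. The $\chi$-part of the unit group then yields an $r\times2r$ matrix of algebraically independent logarithms. This way of producing independent entries goes back to work on Leopoldt's conjecture by Jaulent \cite{Jau} and Laurent \cite{Lau}, and we use it in the form given by Maksoud \cite[\S4]{Mak}.

These matrices serve twice. They first show that the decomposition group of a $p$-adic prime meets the other decomposition groups trivially. As with the boundary of an acylindrical $3$-manifold \cite{Joh}, this forces any isomorphism $\sigma$ to preserve the decomposition groups at $p$. Consequently $\sigma$ relates the matrices of the two fields by linear substitutions, about whose coefficients we know nothing except that they are local. The key observation is that there are far fewer such coefficients than characters $\chi$. A count of transcendence degrees then shows that, for most $\chi$, the two fields give the same induced representation. From this we obtain an isomorphism of fields, by an argument on monomial representations which was used by Cornelissen, de Smit, Li, Marcolli and Smit \cite{CSLMS}.

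The work closest to ours in its tools is the preprint \cite{PP} on the pro-$p$ anabelian geometry of number fields with a complex prime. There, following a method of Takahashi, the weak $p$-adic Schanuel conjecture serves to recover the residue characteristics of primes. Residue characteristics carry no information when $S=S_p(K)$, and our argument uses the primes above $p$ to reconstruct the field.

Section \ref{sec:logs} contains the transcendence input and its consequences for Artin representations. In Section \ref{sec:characters} we apply them to characters of $\Z_p$-extensions. Decomposition groups are studied in Section \ref{sec:decomposition}. The fields are reconstructed in Section \ref{sec:reconstruction}, where all the results stated above are proved.

\section{Logarithms of algebraic numbers}\label{sec:logs}

From now on $p$ is a prime number. Number fields are subfields of $\Qb$, and $G_F=\Gal(\Qb/F)$. We regard $\Qb$ as a subfield of $\Qpb$ by means of a fixed embedding. Let $\log_p\colon\Qpb^\times\to\Qpb$ be Iwasawa's logarithm. Its kernel is generated by the roots of unity and the rational powers of $p$.

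\subsection{Algebraic independence}
The following statement is \cite[Conjecture 3.10]{CM}. For the announcement of its proof, see \cite{OAIa} and \cite[\S3]{PP}.

\begin{theorem}[OpenAI]\label{thm:logs}
Any $\Q$-linearly independent family of elements of $\log_p(\Qb^\times)$ is algebraically independent over $\Q$.
\end{theorem}

The choice of branch is immaterial here, since each element of $\log_p(\Qb^\times)$ is a rational multiple of the logarithm of an algebraic number close to $1$.

Put $\cM=\Qb\otimes_\Z\Qb^\times$ and let $\cE\subset\cM$ be the subspace spanned by the algebraic units. The group $G_\Q$ acts on these $\Qb$-vector spaces through the second factor. Let $\lambda\colon\cM\to\Qpb$ be the linear map $a\otimes\alpha\mapsto a\log_p\alpha$.

\begin{lemma}\label{lem:lambda}
If a family in $\cM$ is linearly independent modulo the line $\Qb\otimes p$, then its image under $\lambda$ is algebraically independent over $\Qb$.
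\end{lemma}
\begin{proof}
Complete $p$ to a basis of $\Q\otimes\Qb^\times$. The logarithms of the other basis vectors are linearly independent over $\Q$, hence algebraically independent over $\Qb$ by Theorem \ref{thm:logs}. The numbers under consideration are linearly independent linear forms in these logarithms, with coefficients in $\Qb$.
\end{proof}

\subsection{Matrices attached to Artin representations}
By an Artin representation we mean a finite-dimensional $\Qb$-linear representation of $G_\Q$ with open kernel.

\begin{proposition}\label{prop:generic}
Let $V_1,\ldots,V_k$ be pairwise non-isomorphic, non-trivial, irreducible Artin representations. For each $a$, let $(t_{a,j})_j$ be a linearly independent family in $V_a$ and let $(b_{a,i})_i$ be a linearly independent family in $\Hom_{G_\Q}(V_a,\cM)$. Then the numbers $\lambda(b_{a,i}(t_{a,j}))$ are algebraically independent over $\Qb$.
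\end{proposition}
\begin{proof}
By Schur's lemma, the evaluation map $\bigoplus_a\Hom_{G_\Q}(V_a,\cM)\otimes V_a\to\cM$ is injective. Its image contains no non-zero invariant vector, so it meets $\Qb\otimes p$ trivially. Now apply Lemma \ref{lem:lambda}.
\end{proof}

For an Artin representation $V$, put $e(V)=\dim\Hom_{G_\Q}(V,\cE)$. This is zero if $V$ is trivial. If $V$ is irreducible and non-trivial, Dirichlet's unit theorem shows that $e(V)$ is the dimension of the subspace fixed by a complex conjugation. For $b\in\Hom_{G_\Q}(V,\cM)$ we extend $\lambda\circ b$ to a linear form on $V\otimes_{\Qb}\Qpb$, and we set
\[
\cH(V)=\bigcap_{b\in\Hom_{G_\Q}(V,\cE)}\ker(\lambda\circ b)\ \subset\ V\otimes_{\Qb}\Qpb .
\]
Given bases $(b_i)$ of $\Hom_{G_\Q}(V,\cE)$ and $(t_j)$ of $V$, the space $\cH(V)$ is the kernel of the $e(V)\times\dim V$ matrix
\begin{equation}\label{eq:MV}
M_V=\big(\lambda(b_i(t_j))\big)_{i,j}.
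\end{equation}

\begin{corollary}\label{coro:dimH}
For every Artin representation $V$, one has $\dim\cH(V)=\dim V-e(V)$.
\end{corollary}
\begin{proof}
Both sides are additive in $V$, and they agree for the trivial representation. If $V$ is irreducible and non-trivial, then $e(V)\leq\dim V$, and $M_V$ has rank $e(V)$ by Proposition \ref{prop:generic}.
\end{proof}

\section{Characters of $\Z_p$-extensions}\label{sec:characters}

\subsection{Class field theory}\label{sec:cft}
For a topological group $B$, we write $\Hom(B,\Qpb)$ for $\Hom_{\mathrm{cont}}(B,\Q_p)\otimes_{\Q_p}\Qpb$. Let $F$ be a number field and let $\Sigma_F$ be the set of its embeddings into $\Qb$. Let $V_F$ be the Artin representation with basis $\Sigma_F$. Each $x\in\Sigma_F$ determines a prime $u\mid p$ of $F$ and an element $\log_p\circ\, x$ of $\Hom(F_u^\times,\Qpb)$. As $x$ runs over the embeddings which determine a given $u$, these elements restrict to a basis of $\Hom(\cO_{F_u}^\times,\Qpb)$, and together with the valuation $\ord_u$ they form a basis of $\Hom(F_u^\times,\Qpb)$. If $u\nmid p$, the latter space is spanned by $\ord_u$. For a finite set $T$ of finite primes of $F$, we may therefore write
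\begin{equation}\label{eq:LT}
\begin{aligned}
\cL_T(F)&:=\bigoplus_{u\in T}\Hom(F_u^\times,\Qpb)\oplus\bigoplus_{u\mid p,\ u\notin T}\Hom(\cO_{F_u}^\times,\Qpb)\\
&\phantom{:}=(V_F\otimes\Qpb)\oplus\bigoplus_{u\in T}\Qpb\cdot\ord_u .
\end{aligned}
\end{equation}
We call $\Sigma_F\cup\{\ord_u\}_{u\in T}$ the \emph{standard basis} of $\cL_T(F)$.

\begin{lemma}\label{lem:cft}
Taking local components identifies $\Hom(G_F,\Qpb)$ with the space of elements of $\cL_T(F)$ which vanish on the diagonal image of $\cO_{F,T}^\times$.
\end{lemma}
\begin{proof}
The quotient of the group of $T$-id\`eles by $\cO_{F,T}^\times$ is an open subgroup of finite index in the id\`ele class group. Hence its continuous homomorphisms to $\Q_p$ are those of $G_F$. Such homomorphisms are automatically trivial on the archimedean components and on $\cO_{F_u}^\times$ for $u\nmid p$.
\end{proof}

For $\varepsilon\in\Qb\otimes F^\times$, define $b_\varepsilon\colon V_F\to\cM$ by $b_\varepsilon(x)=x(\varepsilon)$. By Frobenius reciprocity, $\varepsilon\mapsto b_\varepsilon$ gives isomorphisms
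\begin{equation}\label{eq:frobenius}
\Qb\otimes F^\times\simeq\Hom_{G_\Q}(V_F,\cM),\qquad \Qb\otimes\cO_F^\times\simeq\Hom_{G_\Q}(V_F,\cE).
\end{equation}
Under \eqref{eq:LT}, the value of $t\in V_F\otimes\Qpb$ at a $T$-unit $\varepsilon$ is $(\lambda\circ b_\varepsilon)(t)$.

Let $\Gamma_F$ be the Galois group over $F$ of the compositum of all its $\Z_p$-extensions. A field isomorphism $\tau\colon F\to F'$ induces an isomorphism $\tau_*\colon\Gamma_F\to\Gamma_{F'}$. Taking $T=\emptyset$ in Lemma \ref{lem:cft} gives $\Hom(\Gamma_F,\Qpb)=\cH(V_F)$. Thus Corollary \ref{coro:dimH} yields the well-known deduction of Leopoldt's conjecture from Theorem \ref{thm:logs} (cf. \cite[\S4.2]{Mak}):
\begin{equation}\label{eq:leopoldt}
\Gamma_F\simeq\Z_p^{\,r_2(F)+1},
\end{equation}
where $r_2(F)$ is the number of complex places of $F$.

\subsection{Regular characters}
Let $L$ be a totally imaginary number field of degree $2r$, and fix a finite Galois extension $N$ of $\Q$ containing $L$. Let $X_n(L)$ be the group of $\Qb^\times$-valued characters of $\Gamma_L/p^n\Gamma_L$. It has order $p^{n(r+1)}$. More generally, if $B\subset\Gamma_L$ is a closed subgroup and $\Gamma_L/B$ has rank $a$, then
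\begin{equation}\label{eq:count}
p^{na}\leq\#\{\chi\in X_n(L)\ :\ \chi(B)=1\}\leq c_B\,p^{na},
\end{equation}
where $c_B$ is the order of the torsion subgroup of $\Gamma_L/B$. All implied constants below are independent of $n$.

For $s\in\Sigma_L$, let $\pi_s\colon G_{sL}\to\Gamma_L$ be the projection onto $\Gamma_{sL}$ followed by $s_*^{-1}$. We say that $\chi\in X_n(L)$ is \emph{regular} if the $2r$ characters $\chi\circ\pi_s$ have pairwise distinct restrictions to $G_N$.

\begin{lemma}\label{lem:regular}
\begin{enumerate}
\item The number of non-regular $\chi\in X_n(L)$ is $O(p^{n(r/2+1)})$.
\item The group $\Aut(L)$ acts faithfully on $\Gamma_L$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $s\neq s'$ be in $\Sigma_L$, and let $B\subset\Gamma_L$ be the image of $G_N$ under $\pi_s-\pi_{s'}$. We claim that $\Gamma_L/B$ has rank at most $r/2+1$. Write $s'=gs$ with $g\in\Gal(N/\Q)$. Since $g\notin\Gal(N/sL)$, the group generated by $g$ and $\Gal(N/sL)$ is $\Gal(N/k)$ for a proper subfield $k$ of $sL$. If $\eta\colon\Gamma_L/B\to\Q_p$ is a continuous homomorphism, then the restriction of $\eta\circ\pi_s$ to $G_N$ determines $\eta$, and it is invariant under conjugation by both $g$ and $\Gal(N/sL)$. By inflation-restriction it extends to $G_k$. Hence \eqref{eq:leopoldt} bounds the rank of $\Gamma_L/B$ by $r_2(k)+1$, and the claim follows since $[k:\Q]\leq r$.

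A non-regular character is trivial on one of these finitely many subgroups $B$, so (1) follows from \eqref{eq:count}. If some $\alpha\neq1$ in $\Aut(L)$ acted trivially on $\Gamma_L$, then $s'=s\alpha$ would give $B=0$, whence $r+1\leq r/2+1$. This proves (2).
\end{proof}

Let $F/L$ be a finite extension whose Galois group $A$ is a quotient of $\Gamma_L$, and let $\chi$ be a character of $A$. The group $A$ acts by precomposition on $V_F$, and on $\cL_T(F)$ if $T$ is stable under $A$. It permutes the standard basis. We write $Y[\chi]$ for the subspace of an $A$-module $Y$ on which $A$ acts through $\chi$, and we put $V_\chi=V_F[\chi]$. Then
\[
V_\chi=\bigoplus_{s\in\Sigma_L}V_{\chi,s},
\]
where $V_{\chi,s}$ is the line spanned by $\sum_{\delta\in A}\chi(\delta)^{-1}x\delta$ for any $x\in\Sigma_F$ extending $s$. The group $G_\Q$ permutes these lines as it permutes $\Sigma_L$, and $G_{sL}$ acts on $V_{\chi,s}$ through $\chi\circ\pi_s$. In other words, $V_\chi$ is the representation induced by $\chi$.

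Since $b_{\delta\varepsilon}(t)=b_\varepsilon(t\delta)$, the isomorphisms \eqref{eq:frobenius} restrict to
\begin{equation}\label{eq:frobenius-chi}
(\Qb\otimes F^\times)[\chi]\simeq\Hom_{G_\Q}(V_\chi,\cM),\qquad(\Qb\otimes\cO_F^\times)[\chi]\simeq\Hom_{G_\Q}(V_\chi,\cE).
\end{equation}
Note also that an element of $\cL_T(F)[\chi]$ vanishes on $\cO_{F,T}^\times$ as soon as it vanishes on $(\Qb\otimes\cO_{F,T}^\times)[\chi]$.

\begin{lemma}\label{lem:induced}
Let $\chi\in X_n(L)$ be regular.
\begin{enumerate}
\item The representation $V_\chi$ is irreducible of dimension $2r$, and $e(V_\chi)=r$.
\item Let $L'\subset N$ be totally imaginary and let $\chi'\in X_n(L')$ be regular. If $V_\chi\simeq V_{\chi'}$, then there is a field isomorphism $\tau\colon L\to L'$ such that $\chi=\chi'\circ\tau_*$.
\end{enumerate}
\end{lemma}
\begin{proof}
The lines $V_{\chi,s}$ are the isotypic components of $V_\chi$ under $G_N$. They are permuted transitively by $G_\Q$, so $V_\chi$ is irreducible. A complex conjugation stabilizes none of them, so its fixed space has dimension $r$. This proves (1). An isomorphism $V_\chi\to V_{\chi'}$ sends a line $V_{\chi,s}$ onto some line $V_{\chi',s'}$. Comparing the stabilizers of these lines and the characters through which they act, we find $sL=s'L'$ and $\chi\circ\pi_s=\chi'\circ\pi_{s'}$. Thus $\tau=s'^{-1}s$ satisfies (2).
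\end{proof}

\subsection{Prescribing local components}
Let $m$ be the largest of the degrees $[L_\gp:\Q_p]$ for $\gp\mid p$. We say that the totally imaginary field $L$ is \emph{well split} if $r\geq9m$. The decomposition group in $\Gamma_L$ of any finite prime is a free $\Z_p$-module. Its rank is at most $m+1$ by local class field theory, and at least $1$ because of the cyclotomic $\Z_p$-extension.

\begin{proposition}\label{prop:prescribe}
Assume that $L$ is well split. Let $\gp\neq\gq$ be finite primes of $L$ with $\gp\mid p$. There is a finite cyclic $p$-extension $F/L$, unramified outside $p$ and totally split at $\gp$ and $\gq$, with the following property. For every prime $\gP\mid\gp$ of $F$ and every $\psi\in\Hom(L_\gp^\times,\Qpb)$, there exists $f\in\Hom(G_F,\Qpb)$ whose local component is $\psi$ at $\gP$ and is zero at all primes above $\gq$.
\end{proposition}
\begin{proof}
By \eqref{eq:count}, at least $p^{n(r-2m-1)}$ characters in $X_n(L)$ are trivial on the decomposition groups of $\gp$ and $\gq$. As $r-2m-1>r/2+1$, Lemma \ref{lem:regular} shows that one of them, say $\chi$, is regular when $n$ is large. Let $F$ be the field cut out by $\chi$, and let $T$ be the set of its primes above $\gp$ or $\gq$.

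Since $\gp$ is totally split, there is an element $f_0\in\cL_T(F)[\chi]$ which is supported above $\gp$ and has component $\psi$ at $\gP$. Let $V'$ be the sum of the lines $V_{\chi,s}$ for which $s$ determines neither $\gp$ nor $\gq$. By Lemma \ref{lem:cft}, it suffices to find $t\in V'\otimes\Qpb$ such that $f_0+t$ vanishes on $(\Qb\otimes\cO_{F,T}^\times)[\chi]$.

The set $T$ consists of two free orbits under $\Gal(F/L)$. By \eqref{eq:frobenius-chi} and Lemma \ref{lem:induced}, this last space therefore has a basis $\varepsilon_1,\ldots,\varepsilon_{r+2}$. We have to solve the linear system
\[
(\lambda\circ b_{\varepsilon_i})(t)=-f_0(\varepsilon_i)\qquad(1\leq i\leq r+2),
\]
which has $\dim V'\geq2r-2m\geq r+2$ unknowns. In a basis of $V'$, its matrix has algebraically independent entries by Proposition \ref{prop:generic}. Its rank is thus $r+2$, and a solution exists.
\end{proof}

\section{Decomposition groups}\label{sec:decomposition}

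In this section $K$ is totally imaginary and contains $\mu_p$, and $S\supseteq S_p(K)$. We put $\Omega=K_S(p)$ and $G=\Gal(\Omega/K)$. For an intermediate field $L$, let $S(L)$ be the set of its primes above $S$. Each $w\in S(\Omega)$ has a decomposition group $D_w\subset G$, and we denote by $\Omega_w$ the union of the completions at $w$ of the number fields in $\Omega$. Unless otherwise stated, $U$ and $U'$ are open subgroups of $G$ with fixed fields $L$ and $L'$. Note that $\Omega$ is also the maximal pro-$p$ extension of $L$ unramified outside $S(L)$.

\subsection{Galois cohomology}
Cohomology is taken with coefficients in $\Fp$, which we identify with $\mu_p$. We first recall the local theory \cite[Chapter VII]{NSW}. Let $E$ be a non-archimedean local field of characteristic zero containing $\mu_p$, and let $\cG_E=\Gal(E(p)/E)$ be the Galois group of its maximal pro-$p$ extension. Put $n_E=[E:\Q_p]$ if $E$ is $p$-adic, and $n_E=0$ otherwise. Then $\HH^i(\cG_E)=\HH^i(E)$. The space $\HH^1(E)=E^\times/E^{\times p}$ has dimension $n_E+2$, and corestriction in degree one is given by the norm. The cup product into $\HH^2(E)\simeq\Fp$ is a perfect pairing, and restriction to an extension of degree divisible by $p$ is zero on $\HH^2(E)$. For $E=K_w$ we simply write $\cG_w$ and $n_w$, so that $D_w$ is a quotient of $\cG_w$.

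The cohomology of $U$ coincides with that of $G_{L,S}$ \cite[\S10.4]{NSW}. Hence Kummer theory and \cite[(8.3.11)]{NSW} give exact sequences
\begin{gather}
0\to\cO_{L,S}^\times/p\to\HH^1(U)\to\Cl_S(L)[p]\to0,\label{eq:H1}\\
0\to\Cl_S(L)/p\to\HH^2(U)\to\bigoplus_{\gq\in S(L)}\HH^2(L_\gq)\xrightarrow{\ \sum\mathrm{inv}\ }\Fp\to0,\label{eq:H2}
\end{gather}
where $\Cl_S(L)$ is the class group of $\cO_{L,S}$. Let $\Sha^i(U)\subset\HH^i(U)$ be the common kernel of the localization maps $\loc_\gq$ for $\gq\in S(L)$. Then $\Sha^2(U)=\Cl_S(L)/p$, and class field theory gives $\Sha^1(U)=\Hom(\Cl_S(L),\Fp)$. Restriction on $\Sha^2$ is induced by the extension of ideals. Corestriction on $\Sha^1$ is dual to the transfer, which is also induced by the extension of ideals. For every closed subgroup $D$ of $G$ we thus have
\begin{equation}\label{eq:duality}
\varprojlim_{U\supseteq D}\Sha^1(U)\simeq\Hom\Big(\varinjlim_{U\supseteq D}\Sha^2(U),\ \Fp\Big).
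\end{equation}

\begin{lemma}\label{lem:criterion}
The group $G$ is of global type in each of the following cases.
\begin{enumerate}
\item One has $n_v<r_2(K)+|S|-2$ for all $v\mid p$. This holds if $n_v<r_2(K)$ for all $v\mid p$.
\item The prime $p$ is odd and $D_v\neq G$ for all $v\mid p$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $U=D_v$ is open for some $v\mid p$. By \eqref{eq:H1} and the unit theorem,
\[
2r_2(K)+2\geq n_v+2\geq\dim\HH^1(U)\geq[L:K]\,r_2(K)+|S(L)|.
\]
This is impossible in case (1). Note that $n_v<r_2(K)$ for all $v\mid p$ forces $|S|\geq3$. In case (2) we have $[L:K]\geq3$, and $|S(L)|\geq2$ because $L_v=K_v$. The inequality fails again.
\end{proof}

If $U$ is normal in $G$ and $v\mid p$, then $[L_v:\Q_p]\leq[L:\Q]/[G:UD_v]$. Therefore, \emph{if $G$ is of global type, then $L$ is well split for every sufficiently small open normal subgroup $U$.}

\subsection{Intersections of decomposition groups}
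The next result replaces the theorem of F.~K.~Schmidt used in the proof of Theorem \ref{THM:NU}.

\begin{theorem}\label{thm:malnormal}
Assume that $G$ is of global type.
\begin{enumerate}
\item The map $\cG_w\to D_w$ is an isomorphism for every $w\in S(\Omega)$.
\item If $v\neq w$ are in $S(\Omega)$ and $v\mid p$, then $D_v\cap D_w=1$.
\end{enumerate}
\end{theorem}
\begin{proof}
For $w\nmid p$, claim (1) is standard (cf. \cite[\S2]{Iv14}). Indeed, if $\pi\in K^\times$ generates a positive power of the prime below $w$, then $\Omega$ contains $K(\mu_{p^\infty},\pi^{1/p^\infty})$. Hence $\Omega_w/K_w$ has infinite residue degree and infinite ramification index. Since the inertia subgroup and the unramified quotient of $\cG_w$ are both isomorphic to $\Z_p$, this gives $\Omega_w=K_w(p)$.

Now let $v\mid p$ and $w\neq v$. Such a $w$ exists for every $v$, as $D_v\neq G$. Let $H\subset\cG_v$ be the preimage of $D_v\cap D_w$, and let $M\subset\Omega_v$ be its fixed field. Both remaining assertions will follow once we know that $H=1$.

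Let $E$ be a finite extension of $K_v$ inside $M$, and let $\psi\colon\cG_E\to\Q_p$ be a continuous homomorphism. We claim that $\psi(H)=0$. Choose an open normal subgroup $U$ so small that $L$ is well split, that $E\subset L_v$, and that $v$ and $w$ lie above distinct primes $\gp$ and $\gq$ of $L$. Apply Proposition \ref{prop:prescribe} to the restriction of $\psi$ to $\cG_{L_v}$. We obtain a field $F\subset\Omega$ such that $W=\Gal(\Omega/F)$ contains $U\cap D_v$ and $U\cap D_w$. We also obtain an element $f\in\Hom(G_F,\Qpb)=\Hom(W,\Qpb)$ which induces $\psi$ on $\cG_{L_v}$ and vanishes on $U\cap D_w$. Given $h\in H$, choose $j\geq1$ such that $h^j\in\cG_{L_v}$. The image of $h^j$ in $G$ lies in $U\cap D_v\cap D_w$, and evaluating $f$ on it gives $j\psi(h)=0$. This proves the claim.

Thus $M$ contains all the $\Z_p$-extensions of $E$, and in particular a $\Z_p^2$-extension. Moreover, the image $H_E$ of $H$ in $\cG_E^{\mathrm{ab}}$ lies in the torsion subgroup, which local class field theory identifies with the finite group $\mu_{p^\infty}(E)$. Let $E'/E$ be a finite extension inside $M$ and put $E''=E'\cap E(\mu_{p^\infty})$. As $H_{E'}\subset\mu_{p^\infty}(E')\subset E''$, we have
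\[
H_E=\mathrm{N}_{E'/E}(H_{E'})=\mathrm{N}_{E''/E}(H_{E'})^{[E':E'']}\subset\mu_{p^\infty}(E)^{[E':E'']}.
\]
Letting $E'$ grow in the $\Z_p^2$-extension makes $[E':E'']$ an arbitrarily large power of $p$, so $H_E=1$. Hence $M$ contains every abelian $p$-extension of each of its finite layers $E$. It follows that $M$ has no cyclic extension of degree $p$, that is, $H=1$.
\end{proof}

\subsection{The local correspondence}
For a closed subgroup $D$ of $G$, we define
\[
R(D)=\varprojlim_{U\supseteq D}\HH^1(U),
\]
the limit being taken with respect to corestriction. This space depends only on the pair of pro-$p$ groups $(G,D)$. It is an analogue of the relative end invariants of discrete groups (cf. \cite{KR}).

\begin{proposition}\label{prop:R}
If $G$ is of global type and $v\mid p$, then $R(D_v)=0$.
\end{proposition}
\begin{proof}
Let $(x_U)\in R(D_v)$. For $D_v\subset U'\subset U$ and $\gq\in S(L)$, one has
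\begin{equation}\label{eq:cor}
\loc_\gq(x_U)=\sum_{\gq'\mid\gq}\mathrm{N}_{L'_{\gq'}/L_\gq}\big(\loc_{\gq'}(x_{U'})\big).
\end{equation}
Suppose first that $\gq$ does not lie below $v$. Denoting Frattini subgroups by $\Phi$, consider the set
\[
Z=\bigcup_{w\mid\gq}\big((U\cap D_w)\smallsetminus\Phi(U\cap D_w)\big).
\]
It is the union of the $U$-conjugates of one compact set, so it is compact. By Theorem \ref{thm:malnormal}\,(2) it does not meet $D_v$. We may therefore choose $U'$ disjoint from $Z$. By Theorem \ref{thm:malnormal}\,(1), each field $L'_{\gq'}$ in \eqref{eq:cor} then contains the maximal abelian extension of $L_\gq$ of exponent $p$, whose norm group is $L_\gq^{\times p}$. Hence $\loc_\gq(x_U)=0$.

Now apply \eqref{eq:cor} to the prime below $v$. By what precedes, only the prime of $L'$ below $v$ contributes. Since $L'_v=L_v=K_v$, the class $a=\loc_v(x_U)\in\HH^1(K_v)=\HH^1(D_v)$ does not depend on $U$. Any $b\in\HH^1(D_v)$ is the restriction of some $y\in\HH^1(U)$ for a suitable $U\supseteq D_v$. The local invariants of $x_U\cup y$ add up to zero by \eqref{eq:H2}, so $a\cup b=0$. By local duality, $a=0$.

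We have shown that $x_U\in\Sha^1(U)$ for all $U$. On the other hand, $\varinjlim\Sha^2(U)$ is a subspace of $\varinjlim\HH^2(U)=\HH^2(D_v)=\HH^2(K_v)$, and this subspace is zero by the definition of $\Sha^2$. We conclude by \eqref{eq:duality} that $(x_U)=0$.
\end{proof}

The vanishing of $R(D)$ is what allows one to run Neukirch's argument \cite{Neu} in spite of the class groups. In the next lemma, $G$ is not assumed to be of global type.

\begin{lemma}\label{lem:neukirch}
Let $D$ be a closed subgroup of $G$ which is isomorphic to $\cG_E$ for some $p$-adic field $E\supset\mu_p$. If $R(D)=0$, then $D$ is an open subgroup of $D_w$ for some $w\in S(\Omega)$.
\end{lemma}
\begin{proof}
By \eqref{eq:duality} we have $\varinjlim_{U\supseteq D}\Sha^2(U)=0$. Choose an open subgroup $U_0\supseteq D$, with fixed field $L_0$, and a class $\xi\in\HH^2(U_0)$ whose restriction to $D$ is non-zero. For $D\subset U\subset U_0$, the restriction of $\xi$ to $U$ cannot lie in $\Sha^2(U)$. Let $T_U$ be the set of $w\in S(\Omega)$ such that $\xi$ has a non-zero image in $\HH^2(L_w)$. By \eqref{eq:H2}, it consists of all primes above a finite non-empty subset of $S(L)$, so it is a non-empty profinite set. As $T_U$ decreases with $U$, some $w$ belongs to every $T_U$.

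Restriction from $\HH^2(L_{0,w})$ to $\HH^2(L_w)$ is then non-zero, so that $L_w=L_{0,w}$ for all $U$. This means that $U_0\cap D_w$ is contained in every $U$, and therefore in $D$. Moreover, $\xi$ restricts non-trivially to $U_0\cap D_w$. A proper closed subgroup of $D$ lies in a subgroup of index $p$, to which every class of $\HH^2(D)$ restricts trivially. Hence $D=U_0\cap D_w$.
\end{proof}

Consider now two pairs $(K_i,S_i)$ as in Theorem \ref{THM:pro-p}, and write $G_i=\Gal(\Omega_i/K_i)$ for their pro-$p$ groups.

\begin{theorem}\label{thm:correspondence}
Let $\sigma\colon G_1\to G_2$ be an isomorphism, and assume that $G_1$ is of global type. Then $G_2$ is of global type, and there is a bijection $v\mapsto v'$ between the $p$-adic primes of $\Omega_1$ and those of $\Omega_2$ such that $\sigma(D_v)=D_{v'}$ and $(gv)'=\sigma(g)v'$ for all $g\in G_1$.
\end{theorem}
\begin{proof}
Let $v$ be a $p$-adic prime of $\Omega_1$. By Theorem \ref{thm:malnormal}, Proposition \ref{prop:R} and Lemma \ref{lem:neukirch}, the group $\sigma(D_v)$ is open in $D_w$ for some $w\in S_2(\Omega_2)$. If $g\in\sigma^{-1}(D_w)$, then $D_v\cap D_{gv}$ has finite index in $D_v$, so $gv=v$ by Theorem \ref{thm:malnormal}. Therefore $\sigma(D_v)=D_w$. Counting generators gives $n_v+2\leq n_w+2$, and in particular $w\mid p$.

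Choose one prime $v_j$ of $\Omega_1$ above each $p$-adic prime of $K_1$, and let $w_j$ be attached to $v_j$ as above. The groups $D_{v_j}$ are pairwise non-conjugate by Theorem \ref{thm:malnormal}, so the $w_j$ lie above distinct primes of $K_2$. Since $\sigma$ induces an isomorphism $\Gamma_{K_1}\simeq\Gamma_{K_2}$, the two fields have the same degree by \eqref{eq:leopoldt}. Hence
\[
\sum_jn_{w_j}\geq\sum_jn_{v_j}=[K_1:\Q]=[K_2:\Q],
\]
and every $p$-adic prime of $K_2$ lies below some $w_j$. Thus $\sigma$ maps the set of decomposition groups at $p$ in $G_1$ onto the corresponding set for $G_2$. In particular, $G_2$ is of global type. By Theorem \ref{thm:malnormal}, a $p$-adic prime of $\Omega_1$ or $\Omega_2$ is determined by its decomposition group. This gives the bijection and its equivariance.
\end{proof}

\section{Reconstruction of the number field}\label{sec:reconstruction}

\subsection{Preliminaries}
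We first reduce the problem to the abelian groups $\Gamma_L$. Their use for this purpose is already present in Shimizu's work \cite{Sh22,Sh23}.

\begin{lemma}\label{lem:gluing}
For $i=1,2$, let $\Omega_i$ be any Galois extension of a number field $K_i$, and let $\sigma\colon\Gal(\Omega_1/K_1)\to\Gal(\Omega_2/K_2)$ be an isomorphism. Assume that, for every sufficiently small open normal subgroup $U$ of $\Gal(\Omega_1/K_1)$, the fixed fields $L_1$ of $U$ and $L_2$ of $\sigma(U)$ satisfy the following conditions.
\begin{enumerate}
\item[(a)] Each $L_i$ is totally imaginary, and all its $\Z_p$-extensions lie in $\Omega_i$.
\item[(b)] The isomorphism $\sigma_U\colon\Gamma_{L_1}\to\Gamma_{L_2}$ induced by $\sigma$ equals $(\tau_U)_*$ for some field isomorphism $\tau_U\colon L_1\to L_2$.
\end{enumerate}
Then there is a unique field isomorphism $\tau\colon\Omega_1\to\Omega_2$ such that $\sigma(g)=\tau g\tau^{-1}$ for all $g$, and it satisfies $\tau(K_1)=K_2$.
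\end{lemma}
\begin{proof}
By Lemma \ref{lem:regular}\,(2), an isomorphism $L_1\to L_2$ is determined by the map it induces on $\Gamma_{L_1}$. An element $g\in\Gal(\Omega_1/K_1)$ acts on $\Gamma_{L_1}$ by conjugation, so $\sigma_U\circ g_*=\sigma(g)_*\circ\sigma_U$. Hence $\tau_U\circ g=\sigma(g)\circ\tau_U$ on $L_1$.

If $U'\subset U$, this equivariance shows that $\tau_{U'}$ maps $L_1$ onto $L_2$. The map which it induces on $\Gamma_{L_1}$ agrees with $\sigma_U$ on the image of $U'$. That image has finite index and $\Gamma_{L_2}$ is torsion-free, so the two maps are equal. Therefore $\tau_{U'}$ extends $\tau_U$, and the $\tau_U$ glue to an isomorphism $\tau$ with $\tau g=\sigma(g)\tau$. Taking fixed fields gives $\tau(K_1)=K_2$. Finally, any such $\tau$ induces $\sigma_U$ on $\Gamma_{L_1}$, so its restriction to $L_1$ must be $\tau_U$.
\end{proof}

\subsection{A count of transcendence degrees}
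We return to the situation of Theorem \ref{thm:correspondence}. Let $U$ be an open normal subgroup of $G_1$ such that the fixed fields $L_1$ of $U$ and $L_2$ of $\sigma(U)$ are well split. Since both groups are of global type, this holds whenever $U$ is small enough.

\begin{theorem}\label{thm:abelian}
The isomorphism $\sigma_U\colon\Gamma_{L_1}\to\Gamma_{L_2}$ is equal to $\tau_*$ for some field isomorphism $\tau\colon L_1\to L_2$.
\end{theorem}

By \eqref{eq:leopoldt}, the fields $L_1$ and $L_2$ have the same degree $2r$. Let $m\leq r/9$ be the largest of their local degrees at $p$. We define regular characters for both fields by means of a single Galois number field $N\supset L_1L_2$.

For $n\geq1$, let $F_i/L_i$ be the extension with Galois group $\Gamma_{L_i}/p^n\Gamma_{L_i}$, and put $W_i=\Gal(\Omega_i/F_i)$. Then $\sigma(W_1)=W_2$, and we use $\sigma$ to identify the two groups $\Gal(F_i/L_i)$ with a single group $A$ of order $p^{n(r+1)}$. A character $\chi$ of $A$ thus defines characters $\chi_i\in X_n(L_i)$ with $\chi_1=\chi_2\circ\sigma_U$. We abbreviate $\cL_{S_p(F_i)}(F_i)$ to $\cL_i$, and we view $\Hom(G_{F_i},\Qpb)$ as a subspace of $\cL_i$ by Lemma \ref{lem:cft}.

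\begin{lemma}\label{lem:phi}
There is an $A$-equivariant isomorphism $\phi\colon\cL_1\to\cL_2$ which maps $\Hom(G_{F_1},\Qpb)$ onto $\Hom(G_{F_2},\Qpb)$, and whose matrix in the standard bases has entries in a field $\Qb\subset k_n\subset\Qpb$ such that
\[
\trdeg(k_n/\Qb)=O(p^{nr}).
\]
\end{lemma}
\begin{proof}
By Theorem \ref{thm:malnormal}\,(1) and local class field theory, $\cL_i$ is the space of families
\[
(f_v)\in\prod_{v\mid p}\Hom(W_i\cap D_v,\Qpb)
\]
which are invariant under conjugation by $W_i$, where $v$ runs over the $p$-adic primes of $\Omega_i$. In this description $A$ acts by conjugation, and $\Hom(G_{F_i},\Qpb)=\Hom(W_i,\Qpb)$ is embedded by restriction. By Theorem \ref{thm:correspondence}, $\sigma$ transports all of these data. This defines $\phi$.

The matrix of $\phi$ is block diagonal, with one square block of size $[F_{1,u}:\Q_p]+1$ for each $p$-adic prime $u$ of $F_1$. The decomposition group of $u$ in $A$ is generated by $m+1$ elements and killed by $p^n$, so this size is at most $mp^{n(m+1)}+1$. Since $\phi$ is equivariant and $A$ permutes the standard bases, two blocks in the same $A$-orbit have the same set of entries. There are at most $2r$ orbits. The number of distinct entries is therefore $O(p^{2n(m+1)})$, and $2(m+1)\leq r$.
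\end{proof}

Call a character $\chi$ of $A$ \emph{good} if, for $i=1,2$, the character $\chi_i$ is regular and is non-trivial on the decomposition group of every $p$-adic prime of $L_i$. By Lemma \ref{lem:regular} and \eqref{eq:count}, all but $O(p^{nr})$ characters are good.

Let $\chi$ be good. The permutation representation of $A$ on $S_p(F_i)$ does not contain $\chi$. Hence $\cL_i[\chi]=V_{\chi_i}\otimes\Qpb$, and the $p$-units of $F_i$ have the same $\chi$-part as its units. By Lemma \ref{lem:cft} and \eqref{eq:frobenius-chi}, it follows that $\Hom(G_{F_i},\Qpb)[\chi]=\cH(V_{\chi_i})$. Therefore $\phi$ restricts to an isomorphism
\begin{equation}\label{eq:phi-chi}
\phi_\chi\colon V_{\chi_1}\otimes_{\Qb}k_n\longrightarrow V_{\chi_2}\otimes_{\Qb}k_n
\end{equation}
which, after extension of scalars to $\Qpb$, maps $\cH(V_{\chi_1})$ onto $\cH(V_{\chi_2})$.

\begin{proposition}\label{prop:isomorphic}
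For all but $O(p^{nr})$ good characters $\chi$ of $A$, the Artin representations $V_{\chi_1}$ and $V_{\chi_2}$ are isomorphic.
\end{proposition}
\begin{proof}
Let $\mathcal{R}$ be a set of representatives for the isomorphism classes of the $V_{\chi_i}$, where $\chi$ is good and $i=1,2$. By Lemma \ref{lem:induced}, each $V\in\mathcal{R}$ is irreducible, and a matrix $M_V$ as in \eqref{eq:MV} has size $r\times2r$. Fix such a matrix for each $V$. By Proposition \ref{prop:generic}, the entries of all these matrices form a family $\mathcal{B}$ which is algebraically independent over $\Qb$.

Let $\mathcal{B}'\subset\mathcal{B}$ be a transcendence basis of $k_n(\mathcal{B})$ over $k_n$. Then
\[
|\mathcal{B}|\leq\trdeg(k_n(\mathcal{B})/\Qb)=|\mathcal{B}'|+\trdeg(k_n/\Qb).
\]
Call $V\in\mathcal{R}$ exceptional if some entry of $M_V$ lies outside $\mathcal{B}'$. By Lemma \ref{lem:phi}, there are $O(p^{nr})$ exceptional representations. For given $V$ and $i$, at most $2r$ characters $\chi$ satisfy $V_{\chi_i}\simeq V$, because $\chi_i$ must occur in the restriction of $V$ to $G_{L_i}$. After discarding $O(p^{nr})$ characters, we may thus assume that the representatives $V_1$ of $V_{\chi_1}$ and $V_2$ of $V_{\chi_2}$ are not exceptional.

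Suppose that $V_1\neq V_2$. The $4r^2$ entries of $M_{V_1}$ and $M_{V_2}$ are then algebraically independent over $k_n$. Identify $V_{\chi_i}$ with $V_i$ over $\Qb$, and let $P\in\GL_{2r}(k_n)$ be the matrix of \eqref{eq:phi-chi}. The entries of the square matrix
\[
\begin{pmatrix}M_{V_1}\\ M_{V_2}P\end{pmatrix}
\]
are obtained from the previous ones by an invertible $k_n$-linear substitution. They are again algebraically independent over $k_n$, so this matrix is invertible. However, $P$ maps $\ker M_{V_1}$ onto $\ker M_{V_2}$, so the matrix kills the $r$-dimensional space $\ker M_{V_1}$. This contradiction shows that $V_1=V_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:abelian}]
Let $I$ be the finite, possibly empty, set of field isomorphisms $L_1\to L_2$. By Proposition \ref{prop:isomorphic} and Lemma \ref{lem:induced}\,(2), all but $O(p^{nr})$ characters $\chi_2\in X_n(L_2)$ satisfy $\chi_2\circ\sigma_U=\chi_2\circ\tau_*$ for some $\tau\in I$. This equality says that $\chi_2$ is trivial on the image $B_\tau\subset\Gamma_{L_2}$ of $\sigma_U-\tau_*$. If $B_\tau\neq0$, then $B_\tau$ has positive rank, and by \eqref{eq:count} only $O(p^{nr})$ characters are trivial on it. Since $X_n(L_2)$ has order $p^{n(r+1)}$ and $n$ is arbitrary, there must exist $\tau\in I$ with $B_\tau=0$.
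\end{proof}

\subsection{Proofs of Theorems \ref{THM:profinite} and \ref{THM:pro-p}}
If $S\supseteq S_p(K)$, then every prime of $S$ ramifies in the extension $K(\mu_{p^\infty},(\cO_{K,S}^\times)^{1/p^\infty})$. This is a prosolvable subextension of $K_S/K$, and it is pro-$p$ if $\mu_p\subset K$. In both theorems, $S_i$ is therefore the set of finite primes which ramify in the extension $\Omega_i/K_i$ under consideration. So an isomorphism $\Omega_1\to\Omega_2$ carrying $K_1$ to $K_2$ automatically carries $S_1$ to $S_2$, and it suffices to check the hypotheses of Lemma \ref{lem:gluing}.

\begin{proof}[Proof of Theorem \ref{THM:pro-p}]
Condition (a) of Lemma \ref{lem:gluing} holds because $\Z_p$-extensions are unramified outside $p$. Condition (b) is Theorem \ref{thm:abelian}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:profinite}]
Let $\Omega_i$ be $K_{i,S_i}$ or its maximal prosolvable subextension over $K_i$, put $G_i=\Gal(\Omega_i/K_i)$, and let $\sigma\colon G_1\to G_2$ be an isomorphism. For every finite subextension $L$ of $\Omega_i/K_i$, the field $\Omega_i$ contains all solvable Galois extensions of $L$ inside $K_{i,S_i}$.

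We first show that $p=p_1$ is invertible on both sides. For any prime number $\ell$, formula \eqref{eq:leopoldt} at $\ell$ shows that $\dim\Hom_{\mathrm{cont}}(G_i,\Q_\ell)\leq r_2(K_i)+1$, with equality if and only if $\Omega_i$ contains every $\Z_\ell$-extension of $K_i$. Equality holds for $\ell=p_i$. Taking $\ell=p_1$ and $\ell=p_2$, we find that $r_2(K_1)=r_2(K_2)$, and then that $\Omega_2$ contains the cyclotomic $\Z_p$-extension of $K_2$. The latter is ramified at all $p$-adic primes, so $S_2\supseteq S_p(K_2)$.

The class number $h$ of $\Q(\mu_{p^a})$ tends to infinity with $a$ \cite[Theorem 4.20]{Was}. Choose $a$ such that $h\geq3$, and let $k$ be the Hilbert class field of $\Q(\mu_{p^a})$. It is a totally imaginary solvable Galois extension of $\Q$ in which no prime number other than $p$ ramifies, so it lies in both $\Omega_1$ and $\Omega_2$. The $p$-adic prime of $\Q(\mu_{p^a})$ is principal, hence it splits into $h$ primes of $k$. For every number field $L\supset k$ and every $\gp\mid p$, we thus have
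\[
[L_\gp:\Q_p]\leq[L:\Q]/h<r_2(L).
\]

Let $U$ be any open normal subgroup of $G_1$ such that the fixed fields $L_1$ of $U$ and $L_2$ of $\sigma(U)$ contain $k$. Condition (a) of Lemma \ref{lem:gluing} is clear. The maximal pro-$p$ quotients of $U$ and $\sigma(U)$ are $G_{L_1,S_1}(p)$ and $G_{L_2,S_2}(p)$, and they are of global type by Lemma \ref{lem:criterion}\,(1). By Theorem \ref{THM:pro-p}, the isomorphism between them induced by $\sigma$ is geometric. Restricting the corresponding field isomorphism to $L_1$ gives condition (b).
\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Corollary \ref{CORO:out}]
By Theorem \ref{THM:profinite}, $\Aut(G_{K,S})$ is the group of automorphisms of $K_S$ which preserve $K$ and $S$. The inner automorphisms correspond to those which are the identity on $K$. Every automorphism of $K$ preserving $S$ extends to $K_S$. Hence $\Out(G_{K,S})$ is the stabilizer of $S$ in $\Aut(K)$, which is $\Aut(\cO_{K,S})$.
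\end{proof}

\begin{proof}[Proof of Corollary \ref{CORO:irregular}]
Let $K=\Q(\mu_p)$ and $S=\{\gp\}$, where $\gp$ is the prime above $p$. Since $\gp$ is principal, $\Cl_S(K)$ is the class group of $K$. If $p$ is regular, then \eqref{eq:H1} and \eqref{eq:H2} show that $G$ is a free pro-$p$ group of rank $(p+1)/2$. In this case $\Out(G)$ surjects onto the infinite group $\GL_{(p+1)/2}(\Z_p)$. If $p$ is irregular, then $\gp$ splits in the $p$-Hilbert class field of $K$, so $G$ is of global type by Lemma \ref{lem:criterion}\,(2). Arguing as in the previous proof, we deduce from Theorem \ref{THM:pro-p} that $\Out(G)\simeq\Gal(K/\Q)\simeq(\Z/p\Z)^\times$.
\end{proof}

\end{document}
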